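\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\title{Multilinear Formulas Are Superpolynomially Weaker\\
Than General Formulas\\[4pt]
\large A Matching--Hankel Degeneration and a Pipelined Matrix Factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, over every field, there are multilinear polynomials that have
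arithmetic formulas of size $s$ but require multilinear formulas of size
$s^{(\log s)^{1-o(1)}}$. No restriction is placed on the depth of the
multilinear formula. This answers, for formulas, the question of Shpilka and
Yehudayoff whether non-multilinear gates help in computing multilinear
polynomials.

The separating polynomial is an $n\times n$ Hankel determinant, written in
coordinates in which it is multilinear. We first show that it degenerates to a
product over any prescribed perfect matching of its variables. For a generic
choice of coordinates it therefore has full rank under every balanced
partition, and a theorem of Raz gives a multilinear lower bound of
$n^{\Omega(\log n)}$.

We then construct general formulas of size $n^{(\log n)^{o(1)}}$ for the same
polynomial. The determinant is recovered from factorizations of $2\times2$
matrix series. We compute these factorizations one digit of the exponent at a
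time, and overlap the work on different digits.

The result also yields a nearly quadratic gap between general and multilinear
depth, and shows that formulas cannot be made set-multilinear at polynomial
cost.
\end{abstract}

\tableofcontents

\section{Introduction and main result}\label{sec:intro}

An arithmetic formula is \emph{multilinear} if each of its gates computes a
polynomial of degree at most one in every variable. The model goes back to
Nisan and Wigderson \cite{NW}. Raz proved that multilinear formulas for the
determinant and the permanent have size $n^{\Omega(\log n)}$ \cite{Raz09}.
The same bound holds for certain polynomials with polynomial-size multilinear
circuits \cite{Raz06,RY}, and even with polynomial-size multilinear branching
programs \cite{DMPY}.

These results do not show that the restriction costs anything. For the
polynomials just mentioned, the standard general formulas also have size
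$n^{O(\log n)}$. Shpilka and Yehudayoff \cite{SY} asked whether general
formulas can be more efficient than multilinear formulas in computing a
multilinear polynomial. If they could not, Raz's theorem would give a
superpolynomial lower bound for all formulas.

The closest earlier results, to our knowledge, impose a second restriction on
the multilinear formula. Chillara, Limaye, and Srinivasan \cite{CLS} showed,
in characteristic zero, that formulas of size $s$ and product-depth
$o(\log s)$ cannot be made multilinear at polynomial cost \emph{while keeping
their product-depth}. Hrube\v{s} and Yehudayoff \cite{HY} proved a
superpolynomial lower bound for \emph{homogeneous} multilinear formulas
computing elementary symmetric polynomials. In both cases the hard polynomial
has polynomial-size multilinear formulas once the second restriction is
dropped. We obtain a separation with no further restriction.

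\begin{theorem}[Main theorem]\label{thm:main}
Let $\F$ be any field. There is a constant $C$ such that, for every
sufficiently large $s$, some multilinear polynomial $P_s$ over $\F$ has the
following properties:
\begin{enumerate}[label=(\roman*)]
\item $P_s$ has a formula of size at most $s$ and depth at most $\log s$;
\item every multilinear formula for $P_s$ has size at least
\[
s^{\,\log s\,/\,2^{C\sqrt{\log\log s}}}=s^{(\log s)^{1-o(1)}}.
\]
\end{enumerate}
\end{theorem}

The gap is close to the largest that Raz's full-rank criterion can certify.
Some full-rank polynomials have multilinear formulas of size $n^{O(\log n)}$
\cite{Raz06}, so that criterion alone cannot give more than $s^{O(\log s)}$.

\subsection*{The proof at a glance}

Let
\[
\Delta_n(a_0,\ldots,a_{2n-2})=\det(a_{p+q})_{0\le p,q<n}
\]
be the Hankel determinant. For a list of \emph{nodes}
$\alpha=(\alpha_1,\ldots,\alpha_{2n})$, define
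\begin{equation}\label{eq:H}
H_\alpha(x_1,\ldots,x_{2n})
:=\det\Bigl(\sum_{i=1}^{2n}\alpha_i^{\,p+q}x_i\Bigr)_{0\le p,q<n}.
\end{equation}
Each variable multiplies a matrix of rank one, so $H_\alpha$ is multilinear.
We bound its multilinear complexity from below and its general complexity
from above.

\paragraph{Degeneration and interpolation.}
We take the Hankel determinant from Ferman's proof that the complete extended Euclidean
scheme has no polynomial-size circuits of constant depth \cite{Ferman}. (He
reports that Andrews and Wigderson obtained that result independently.) His
key step places powers of a parameter $\eps$ on the anti-diagonals of a Hankel
matrix, so that the determinant terms of weight zero are indexed by the
matchings of a path. He then extracts those terms by interpolation.

Our arguments resemble this step. For the lower bound, we place a parameter
on the nodes,
and any perfect matching can be made to appear in weight zero. For the upper
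bound, we put weights on the diagonals, one parameter for each digit
of the diagonal's index, and remove the parameters by interpolation one at a
time.

\paragraph{New arguments and external ingredients.}
The one substantial external result we use is Raz's lower bound for full-rank
polynomials, stated as Theorem~\ref{thm:raz}. Several of our tools are
classical, and we reprove the forms we need. These include Wiener--Hopf
factorization \cite{CG}, the link between Toeplitz determinants and
$2\times2$ factorization problems (see, for example, \cite{BDJ}), and
Strassen's expansion around the identity \cite{Strassen}. Newton iteration on
structured matrices in an auxiliary parameter was developed by Pan
\cite{Pan}. Our restarts after blocks of steps are similar in spirit to those
of Saks and Zhou \cite{SZ}. Determinants closely related to $H_\alpha$ appear
in the work of Hu, van Melkebeek, and Morgan on identity testing \cite{HMM}.

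\paragraph{Step 1: every matching occurs inside the Hankel determinant.}
Given a partition of the variables into two halves, pair each variable with
one on the other side, and let the nodes of each pair collide. In the limit,
$H_\alpha$ becomes a product of $n$ sums, one for each pair. This product has
full rank for the given partition. Different partitions need different
limits. However, rank cannot increase in a limit, so one generic choice of
nodes serves all of them.

\begin{theorem}[Multilinear lower bound]\label{thm:lower}
Let $\F$ be infinite. For every $n\ge2$ there is an $\alpha\in\F^{2n}$ such
that every multilinear formula for $H_\alpha$ has size $n^{\Omega(\log n)}$.
In characteristic zero one may take $\alpha_i=2^{2^{3ni}}$.
\end{theorem}

\paragraph{Step 2: general formulas are smaller.}
The classical parallel algorithms for determinants give depth $O(\log^2n)$
\cite{BGH}, which only matches the lower bound. Any depth $o(\log^2n)$ would
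give a separation. We prove the following bound from first principles, without
trying to optimize its second factor.

\begin{theorem}[General upper bound]\label{thm:upper}
There is an absolute constant $C_0$ with the following property. Let $n\ge4$
and
\[
D(n):=\log n\cdot2^{C_0\sqrt{\log\log n}}.
\]
Over every field with at least $2^{D(n)}$ elements, $\Delta_n$ has a formula
of depth at most $D(n)$.
\end{theorem}

The proof reduces $\Delta_n$ to splitting a matrix series in $z$ and $t$ into
a factor with negative powers of $z$ and a factor with nonnegative powers. The
precision in $t$ can be raised in stages, and the sign of an exponent of $z$
can be decided digit by digit. This gives a grid of smaller problems of the
same kind. Each cell depends only on two neighbors, so the depth is governed
by the perimeter of the grid and not by its area.

\paragraph{Step 3: comparing the two bounds.}
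We choose $n$ so that $D(n)$ is about $\log s$. The lower bound
$n^{\Omega(\log n)}$ then becomes the bound in Theorem~\ref{thm:main}. Finite
fields need a short additional argument, given in Section~\ref{sec:main}.

\section{Computational models and conventions}\label{sec:models}

Logarithms have base two, $[k]=\{1,\ldots,k\}$, and $x^S=\prod_{i\in S}x_i$.
All implied constants are absolute.

\subsection{General and multilinear formulas}

\begin{definition}[Formula]
A formula over $\F$ is a binary tree whose leaves carry variables or elements
of $\F$, and whose internal gates carry $+$ or $\times$. Its size is its
number of leaves, and its depth is its height. It is multilinear if every gate
computes a multilinear polynomial.
\end{definition}

The \emph{depth of a polynomial} is the least depth of a formula computing it.
The depth of a polynomial map is the largest depth of one of its coordinates.
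A formula of depth $d$ has size at most $2^d$, so for upper bounds we only
need to track depth. The depth of a composition is at most the sum of the
depths. Forming a product or an $\F$-linear combination of $E$ terms adds at
most $1+\lceil\log E\rceil$.

\subsection{Coefficient matrices}

\begin{definition}[Full rank]
Let $f$ be multilinear in $x_1,\ldots,x_{2n}$. A \emph{balanced partition} is
a partition $[2n]=Y\sqcup Z$ with $|Y|=|Z|=n$. The matrix $M_{Y,Z}(f)$ has
rows indexed by $A\subseteq Y$ and columns indexed by $B\subseteq Z$. Its
$(A,B)$ entry is the coefficient of $x^{A\cup B}$ in $f$. We say that $f$ has
\emph{full rank} if $M_{Y,Z}(f)$ is nonsingular for every balanced partition.
\end{definition}

\begin{theorem}[Raz \cite{Raz06}; see also \cite{RY}]\label{thm:raz}
Over any field, every multilinear formula computing a full-rank polynomial in
$2n$ variables has size $n^{\Omega(\log n)}$.
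\end{theorem}

\subsection{Interpolation}

\begin{lemma}[Depth of a coefficient]\label{lem:interp}
Let $E\ge1$, and let $Q(x,\eps)\in\F[x][\eps,\eps^{-1}]$ have all its
$\eps$-exponents in $[-E,E]$. Suppose that $|\F|>2E+1$ and that $Q(x,\tau)$
has depth at most $d$ for every nonzero $\tau\in\F$. Then every coefficient
of $Q$ with respect to $\eps$ has depth at most $d+1+\lceil\log(2E+1)\rceil$.
\end{lemma}

\begin{proof}
The polynomial $\eps^EQ$ has degree at most $2E$ in $\eps$. Each of its
coefficients is therefore an $\F$-linear combination of the values of $Q$ at
$2E+1$ distinct nonzero points.
\end{proof}

\section{A matching--Hankel degeneration}\label{sec:degeneration}

For $S\subseteq[2n]$, put $V_S=\prod_{i<j,\ i,j\in S}(\alpha_j-\alpha_i)$. The
matrix in \eqref{eq:H} equals $W\operatorname{diag}(x)W^{\mathsf T}$, where
$W=(\alpha_i^p)_{0\le p<n,\,i\in[2n]}$. The Cauchy--Binet formula gives
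Heine's expansion
\begin{equation}\label{eq:heine}
H_\alpha(x)=\sum_{|S|=n}V_S^2\,x^S.
\end{equation}

\begin{theorem}[Perfect matchings inside a Hankel determinant]\label{thm:matching}
Let $\{i_1,j_1\},\ldots,\{i_n,j_n\}$ be a perfect matching of $[2n]$, and let
$\beta_1,\ldots,\beta_n,\eps$ be indeterminates. Set
\[
\alpha_{i_k}=\beta_k,\qquad \alpha_{j_k}=\beta_k+\eps\qquad(k\in[n]).
\]
Then $H_\alpha$ is a polynomial in $\eps$, and
\[
[\eps^0]H_\alpha=\prod_{k<l}(\beta_l-\beta_k)^2\cdot
\prod_{k=1}^n(x_{i_k}+x_{j_k}).
\]
\end{theorem}

\begin{proof}
The difference of two matched nodes is $\pm\eps$. Any other difference has a
nonzero constant term $\beta_l-\beta_k$. Hence the order in $\eps$ of the term
$V_S^2x^S$ in \eqref{eq:heine} is twice the number of matching edges contained
in $S$. Since $|S|=n$, this order is zero exactly when $S$ contains one
endpoint of each edge. For every such $S$, the constant term of $V_S^2$ is
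$\prod_{k<l}(\beta_l-\beta_k)^2$. Summing over these $2^n$ sets proves the
formula.
\end{proof}

\begin{remark}[The case $n=2$]
For $\alpha=(0,1,\eps,1+\eps)$, expansion gives
\[
H_\alpha=(x_1+x_3)(x_2+x_4)+2\eps(x_1x_4-x_2x_3)
+\eps^2(x_1x_3+x_2x_4+x_1x_4+x_2x_3).
\]
The monomials $x_1x_3$ and $x_2x_4$, which correspond to the two edges, first
appear in weight two.
\end{remark}

\begin{lemma}[The full-rank locus is nonempty]\label{lem:locus}
Regard the nodes as indeterminates, and put
\[
\delta_{Y,Z}(\alpha):=\det M_{Y,Z}(H_\alpha),
\qquad
\Phi(\alpha):=\prod_{(Y,Z)}\delta_{Y,Z}(\alpha),
\]
where the product runs over all balanced partitions. Over every field, $\Phi$
is nonzero. Moreover, $\deg\delta_{Y,Z}<2^{3n}$ and $\deg\Phi<2^{5n}$.
\end{lemma}

\begin{proof}
Fix $(Y,Z)$, and choose a perfect matching with $i_k\in Y$ and $j_k\in Z$ for
all $k$. In the coefficient matrix of $\prod_k(x_{i_k}+x_{j_k})$, the entry
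$(A,B)$ is one if $B$ is the set of partners of $Y\setminus A$, and is zero
otherwise. This is a permutation matrix. By Theorem~\ref{thm:matching}, the
substitution made there turns $\delta_{Y,Z}$ into a polynomial with nonzero
constant term in $\eps$. Thus $\delta_{Y,Z}\ne0$, and so $\Phi\ne0$.

Each entry of $M_{Y,Z}(H_\alpha)$ has degree at most $n(n-1)<4^n$. The matrix
has order $2^n$, and there are at most $4^n$ partitions. The degree bounds
follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $\F$ is infinite, some $\alpha\in\F^{2n}$ satisfies $\Phi(\alpha)\ne0$.
Then $H_\alpha$ has full rank, and Theorem~\ref{thm:raz} applies.

It remains to check the stated nodes in characteristic zero. Put $E=2^{3n}$.
Call the sum of the absolute values of the coefficients of an integer
polynomial its norm. Each $V_S^2$ has norm at most $2^{n(n-1)}$, so
$\delta_{Y,Z}$ has norm at most
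\[
(2^n)!\cdot2^{n(n-1)2^n}\le2^{n^22^n}<2^E.
\]
Because $\deg\delta_{Y,Z}<E$, the substitution $\alpha_i=\xi^{E^{i-1}}$ sends
its monomials to distinct powers of $\xi$. The result is a nonzero integer
polynomial in $\xi$ of the same norm. No root of such a polynomial exceeds its
norm in absolute value, so $\xi=2^E$ is not a root. This choice gives
$\alpha_i=2^{E^i}=2^{2^{3ni}}$.
\end{proof}

\begin{remark}[The size of the nodes]
The displayed nodes are large, but each is obtained from $2$ by $O(n^2)$
squarings. Short nodes also exist. By the Schwartz--Zippel lemma, independent
uniform integers from $[2^{6n}]$ give full rank in characteristic zero with
probability at least $1-2^{-n}$.
\end{remark}

\section{Factorization of matrix series}\label{sec:factorization}

In this section and the next, $\F$ is infinite until the last paragraph of the
proof of Theorem~\ref{thm:upper}. For a commutative $\F$-algebra $\RR$, let
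\[
\GG(\RR):=I+t\cdot\operatorname{Mat}_2\bigl(\RR[z,z^{-1}]\bigr)[[t]].
\]
This is a group, with $G^{-1}=\sum_{i\ge0}(I-G)^i$. We write $G_j$ for the
coefficient of $t^j$ in $G$. The \emph{support} of $G$ is the set of pairs
$(h,j)$, with $j\ge1$, such that $z^ht^j$ occurs in $G$.

\begin{definition}[Sign and slope]
A series in $\GG(\RR)$ is \emph{negative} if $h<0$ throughout its support, and
\emph{nonnegative} if $h\ge0$ throughout its support. It has \emph{slope at
most $M$} if $|h|\le jM$ throughout its support.
\end{definition}

Each of these three conditions defines a subgroup of $\GG(\RR)$.

\begin{lemma}[Existence and uniqueness]\label{lem:fact}
Every $G\in\GG(\RR)$ has a unique factorization $G=G_-G_+$ with $G_-$ negative
and $G_+$ nonnegative. Moreover:
\begin{enumerate}[label=(\alph*)]
\item if $G\equiv LR\pmod{t^J}$ with $L$ negative and $R$ nonnegative, then
$G_-\equiv L$ and $G_+\equiv R\pmod{t^J}$;
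\item the coefficients of $G_\pm$ modulo $t^J$ are fixed integer polynomials
in the coefficients of $G$ modulo $t^J$, so factorization commutes with
homomorphisms of $\RR$;
\item if all monomials of $G-I$ lie in a set closed under multiplication, then
so do those of $G_\pm-I$. When $\RR$ is a polynomial ring, these monomials may
involve variables of $\RR$ as well as $z$ and $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Comparing coefficients of $t^j$ in $G=G_-G_+$ gives
\[
(G_-)_j+(G_+)_j=G_j-\sum_{0<i<j}(G_-)_i(G_+)_{j-i}.
\]
Thus $(G_-)_j$ must be the part of the right-hand side with negative powers of
$z$, and $(G_+)_j$ must be the rest. All the assertions follow by induction on
$j$.
\end{proof}

By part (c), the factors of a series of slope at most $M$ have slope at most
$M$.

\begin{definition}[Factorization depth]
For integers $K\ge2$ and $M\ge1$, let $d(K,M)$ be the depth of the polynomial
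map that takes the coefficients modulo $t^K$ of a series of slope at most $M$
to the coefficients of its two factors modulo $t^K$.
\end{definition}

Here a coefficient means a matrix entry of the coefficient of some $z^ht^j$.
Setting inputs to zero and discarding outputs shows that $d$ is nondecreasing
in both arguments. Also
\begin{equation}\label{eq:base}
d(2,M)=0,
\end{equation}
since modulo $t^2$ the factorization only sorts the coefficients of $G_1$.

\begin{lemma}[Series arithmetic]\label{lem:arith}
Let $N\ge2$. For series of slope at most $M$, the product of $k$ series modulo
$t^N$ has depth $O(\log(kNM))$, and the inverse of a series modulo $t^N$ has
depth $O(\log(NM))$.
\end{lemma}

\begin{proof}
Replace each series by its truncation below $t^N$, and replace $G^{-1}$ by
$\sum_{i<N}(I-G)^i$. The required coefficients are now coefficients of a
Laurent polynomial in $z,t$ whose exponents are bounded by a polynomial in
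$k,N,M$.

Give $z$ and $t$ nonzero constant values. Each truncated series becomes a
$2\times2$ matrix whose entries are linear combinations of $O(N^2M)$ inputs
and constants. A balanced product of $i$ such matrices adds depth
$2\lceil\log i\rceil$. Apply Lemma~\ref{lem:interp} to $z$ and then to $t$.
\end{proof}

The lemma covers scalar series too, by regarding them as scalar matrices.

\subsection{Restarting a factorization}

The next lemma multiplies the precision in $t$ by $K$, using one factorization
of precision $K$. The price is a larger slope. The case $K=2$ is a Newton
step.

\begin{lemma}[Restart]\label{lem:restart}
Let $J,M\ge1$ and $K\ge2$. There is a polynomial map of depth at most
\[
d(K,2JM)+O(\log(JKM))
\]
which, for every $G$ of slope at most $M$, takes $G\bmod t^{JK}$ and
$G_\pm\bmod t^J$ to $G_\pm\bmod t^{JK}$.
\end{lemma}

\begin{proof}
Let $L$ and $R$ be the truncations of $G_-$ and $G_+$ below $t^J$, and put
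$E=L^{-1}GR^{-1}$. Then $E\equiv I\pmod{t^J}$, and $E$ has slope at most $M$.
Uniqueness gives
\[
G_-=LE_-,\qquad G_+=E_+R.
\]
By Lemma~\ref{lem:arith}, it suffices to compute $E_\pm\bmod t^{JK}$ from
$E\bmod t^{JK}$.

Introduce a variable $\sigma$, and group the terms of $E$ as
\[
\widetilde E:=I+\sum_{q=1}^{K-1}\sigma^q\sum_{j=qJ}^{(q+1)J-1}E_jt^j.
\]
Regard $\widetilde E$ as a series in $\sigma$ over $\RR[t]$. Each of its
monomials $z^ht^j\sigma^q$ with $q\ge1$ satisfies
\begin{equation}\label{eq:window}
qJ\le j<2qJ,\qquad |h|\le 2qJM.
\end{equation}
In particular, its slope with respect to $\sigma$ is at most $2JM$. The
conditions \eqref{eq:window} are preserved under multiplication, so they hold
for the factors $\widetilde E_\pm$ as well.

Let $\widehat E_\pm$ be the sum of the coefficients of
$\sigma^0,\ldots,\sigma^{K-1}$ in $\widetilde E_\pm$. The difference between
$\widehat E_-\widehat E_+$ and $\widetilde E|_{\sigma=1}$ is a sum of products
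of a coefficient of $\sigma^q$ and a coefficient of $\sigma^{q'}$, with
$q+q'\ge K$. By \eqref{eq:window}, each such product is divisible by $t^{JK}$.
Hence $\widehat E_-\widehat E_+\equiv E\pmod{t^{JK}}$, and
Lemma~\ref{lem:fact}(a) gives
\[
E_\pm\equiv\widehat E_\pm\pmod{t^{JK}}.
\]

Now give $t$ a constant value. The coefficients of $\widetilde E$ become
linear combinations of at most $J$ coefficients of $E$. By
Lemma~\ref{lem:fact}(b), one factorization of depth $d(K,2JM)$, followed by
sums of at most $K$ terms, computes the corresponding value of
$\widehat E_\pm$. Since $\widehat E_\pm$ has degree less than $2JK$ in $t$,
Lemma~\ref{lem:interp} recovers its coefficients.
\end{proof}

\subsection{Factoring one digit at a time}

We next reduce the slope. Let $B\ge2$ and $r\ge1$ be integers, and let
$G\in\GG(\RR)$ have slope at most $B^r$. Write each exponent of $z$ as
\[
h=h'B^{r-1}+\sum_{q<r-1}e_qB^q,\qquad 0\le e_q<B.
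\]
Introduce variables $y_0,\ldots,y_{r-2}$. Let $W_{r-1}$ be the series obtained
from $G$ by replacing each $z^h$ by $z^{h'}\prod_qy_q^{e_q}$. We treat the
$y_q$ as part of the coefficient ring, so they play no role in signs or
slopes.

We use three substitutions, each of which fixes all variables not listed:
\begin{align*}
\theta&:\ t\mapsto tz,\\
\psi_\ell&:\ z\mapsto z^B,\quad y_{\ell-1}\mapsto z &&(1\le\ell<r),\\
\pi_\ell&:\ z\mapsto z^{B^\ell},\quad y_q\mapsto z^{B^q}\ \text{ for }q<\ell
&&(0\le\ell<r).
\end{align*}
These are ring homomorphisms that preserve the degree in $t$, and $\theta$ is
invertible. They satisfy
\begin{equation}\label{eq:collapse}
\pi_{r-1}(W_{r-1})=G,\qquad
\pi_{\ell-1}\circ\psi_\ell=\pi_\ell,\qquad
\pi_0=\mathrm{id}.
\end{equation}

For $\ell=r-1,\ldots,0$, suppose that
$W_\ell\in\GG(\RR[y_0,\ldots,y_{\ell-1}])$ has been defined. Put
\begin{align*}
R_\ell&:=(W_\ell)_+,&
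W'_\ell&:=\theta\bigl((W_\ell)_-\bigr),\\
L_\ell&:=\theta^{-1}\bigl((W'_\ell)_-\bigr),&
C_\ell&:=\theta^{-1}\bigl((W'_\ell)_+\bigr),
\end{align*}
and, if $\ell\ge1$, put $W_{\ell-1}:=\psi_\ell(C_\ell)$. Thus
$W_\ell=L_\ell C_\ell R_\ell$. The two outer factors collect the terms whose
sign is already decided. The central factor is passed on to the next digit.

\begin{lemma}[Digit expansion]\label{lem:digits}
Every $W_\ell$ and $W'_\ell$ has slope at most $B$. In these series and their
factors, the coefficient of $t^j$ has degree at most $j(B-1)$ in each $y_q$.
Furthermore,
\begin{equation}\label{eq:plus}
G_+=\pi_0(R_0)\,\pi_1(R_1)\cdots\pi_{r-1}(R_{r-1}).
\end{equation}
\end{lemma}

\begin{proof}
The bound on the $y$-degrees holds for $W_{r-1}$. It is preserved by
$\theta^{\pm1}$, by $\psi_\ell$, and, by Lemma~\ref{lem:fact}(c), by
factorization.

The series $W_{r-1}$ has slope at most $B$, because $|h|\le jB^r$ implies
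$|h'|\le jB$. Suppose that $W_\ell$ has slope at most $B$. The support of
$(W_\ell)_-$ satisfies $-jB\le h<0$, so the support of $W'_\ell$ satisfies
$-j(B-1)\le h<j$. Hence $W'_\ell$ has slope at most $B$, and both of its
factors satisfy $h<j$. Undoing $\theta$ gives the following conditions on the
supports:
\begin{equation}\label{eq:three}
L_\ell:\ h<-j,\qquad
C_\ell:\ -j\le h<0,\qquad
R_\ell:\ h\ge0.
\end{equation}
An exponent of $z$ in $\psi_\ell(C_\ell)$ has the form $Bh+e$, with
$-j\le h<0$ and $0\le e\le j(B-1)$. It lies in $[-jB,jB]$, so $W_{\ell-1}$ has
slope at most $B$. This completes the induction.

Applying \eqref{eq:collapse} repeatedly to $W_\ell=L_\ell C_\ell R_\ell$ gives
\[
G=\pi_{r-1}(L_{r-1})\cdots\pi_0(L_0)\cdot C_0\cdot
\pi_0(R_0)\cdots\pi_{r-1}(R_{r-1}).
\]
Under $\pi_\ell$, a monomial $z^ht^j\prod_{q<\ell}y_q^{e_q}$ with
$0\le e_q\le j(B-1)$ acquires a $z$-exponent between
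\[
hB^\ell\qquad\text{and}\qquad hB^\ell+j(B^\ell-1).
\]
By \eqref{eq:three}, every $\pi_\ell(L_\ell)$ is negative and every
$\pi_\ell(R_\ell)$ is nonnegative. The series $C_0$ is also negative.
Uniqueness of the factorization proves \eqref{eq:plus}.
\end{proof}

\section{From factorizations to Hankel determinants}\label{sec:upper}

\subsection{Overlapping the digits}

Lemma~\ref{lem:digits} produces a chain of $2r$ factorizations, and
Lemma~\ref{lem:restart} can perform each of them in $m$ stages. Running these
in sequence would take $2rm$ stages. However, a factorization can begin as
soon as its predecessor has finished one stage.

\begin{proposition}[Pipelined factorization]\label{prop:pipeline}
There is an absolute constant $c$ such that, for all integers $K,m\ge2$,
\[
d\bigl(K^m,K^{2m^2}\bigr)\le5m\,d\bigl(K,K^{2m}\bigr)+c\,m^2\log K.
\]
\end{proposition}

\begin{proof}
Put
\[
N=B=K^m,\qquad r=2m,\qquad g=d(K,K^{2m}).
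\]
Let $G$ be the series of slope at most $B^r=K^{2m^2}$ whose permitted
coefficients of $t,\ldots,t^{N-1}$ are independent variables, and whose later
coefficients are zero. All depths below refer to polynomials in these
variables. List the series from Lemma~\ref{lem:digits} as
\[
(X_1,\ldots,X_{4m}):=(W_{r-1},W'_{r-1},W_{r-2},W'_{r-2},\ldots,W_0,W'_0).
\]
A \emph{specialization} of $X_p$ assigns constants from $\F$ to its
$y$-variables. By Lemma~\ref{lem:fact}(b), specialization commutes with
factorization.

For $1\le p\le4m$ and $0\le i\le m$, let $T(p,i)$ be the supremum, over all
specializations of $X_p$, of the depths of the coefficients of its two factors
modulo $t^{K^i}$. Then $T(p,0)=0$.

\smallskip\noindent\emph{The input.}
Each coefficient of a specialization of $X_1$ is a linear combination of at
most $B^{r-1}$ variables. Its depth is at most some $T_0=O(m\log N)$. We put
$T(0,i):=T_0$.

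\smallskip\noindent\emph{Passing to the next series.}
We claim that the coefficients modulo $t^{K^i}$ of every specialization of
$X_{p+1}$ have depth at most $T(p,i)+O(\log N)$.

If $p$ is odd, they are just reindexed coefficients of $(X_p)_-$. If $p$ is
even, then $X_p=W'_\ell$ and $X_{p+1}=\psi_\ell(C_\ell)$ for some $\ell\ge1$.
The coefficients of $C_\ell$ are reindexed coefficients of $(X_p)_+$, and
\[
[z^{k}t^j]\,X_{p+1}=\sum_{Bh+e=k}[y_{\ell-1}^{\,e}z^ht^j]\,C_\ell .
\]
By \eqref{eq:three}, this sum has at most $N$ nonzero terms. Fix values for
$y_0,\ldots,y_{\ell-2}$. For every value of $y_{\ell-1}$, the coefficient
$[z^ht^j]C_\ell$ has depth at most $T(p,i)$ when $j<K^i$. Its degree in
$y_{\ell-1}$ is less than $NB$. Lemma~\ref{lem:interp} proves the claim.

\smallskip\noindent\emph{One stage.}
Let $1\le i\le m$. Apply Lemma~\ref{lem:restart} to a specialization of $X_p$,
with $J=K^{i-1}$ and $M=B$. Since $2JB\le2K^{2m-1}\le K^{2m}$, this adds depth
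at most $g+O(\log N)$. Its inputs are the factors of $X_p$ modulo
$t^{K^{i-1}}$ and the series $X_p$ modulo $t^{K^i}$. Consequently
\[
T(p,i)\le\max\{T(p,i-1),\,T(p-1,i)\}+\kappa,
\qquad \kappa=g+O(\log N).
\]
Induction on $p+i$ gives $T(p,i)\le T_0+(p+i-1)\kappa$ for $p,i\ge1$. In
particular,
\begin{equation}\label{eq:T}
T(p,m)\le5mg+O(m\log N)\qquad(1\le p\le4m).
\end{equation}

\smallskip\noindent\emph{The output.}
Truncate each $R_\ell$ in \eqref{eq:plus} below $t^N$. The resulting product
agrees with $G_+$ modulo $t^N$. Its exponents of $z$ and $t$ are at most
$N^{O(m)}$.

At a point $(z,t)=(\zeta,\tau)$ with nonzero coordinates, each entry of its
$\ell$th factor is a linear combination of $O(N^2B)$ coefficients of $R_\ell$,
specialized at $y_q=\zeta^{B^q}$. These coefficients obey \eqref{eq:T}.
Multiplying the $r$ matrices, and then applying Lemma~\ref{lem:interp} to $z$
and $t$, adds depth $O(m\log N)$. By Lemma~\ref{lem:arith}, computing
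$G_-=GG_+^{-1}$ modulo $t^N$ adds a further $O(m\log N)$. Since
$\log N=m\log K$, the proposition follows.
\end{proof}

\begin{corollary}[Depth of factorization]\label{cor:depth}
For $n\ge4$,
\[
d(n+1,2n)\le\log n\cdot2^{O(\sqrt{\log\log n})}.
\]
\end{corollary}

\begin{proof}
Fix $m\ge2$, and put $K_\nu=2^{m^\nu}$ and
$\gamma_\nu=d(K_\nu,K_\nu^{2m})/m^\nu$. Then $K_{\nu+1}=K_\nu^m$. Equation
\eqref{eq:base} and Proposition~\ref{prop:pipeline} give
\[
\gamma_0=0,\qquad \gamma_{\nu+1}\le5\gamma_\nu+cm.
\]
Thus $\gamma_\nu\le cm5^\nu$.

Now let $\nu$ be the least positive integer with $2^{\nu^2}\ge\log(2n)$, and
take $m=2^\nu$. Then $K_\nu\ge2n$. Minimality gives
$\nu<1+\sqrt{\log\log(2n)}$ and $2^{\nu^2}\le4^\nu\log(2n)$. By monotonicity,
\[
d(n+1,2n)\le d(K_\nu,K_\nu^{2m})
\le c\,10^\nu\,2^{\nu^2}\le c\,40^\nu\log(2n).\qedhere
\]
\end{proof}

\subsection{Recovering the determinant}

Put $f_h=a_{n-1+h}$ for $|h|<n$, and let $f=\sum_hf_hz^h$. For $0\le k\le n$,
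define
\[
\mathcal T_k:=(f_{p-q})_{0\le p,q<k},\qquad
\Theta_k:=\det(I+t\,\mathcal T_k),
\]
with $\Theta_0=1$. Reversing the columns of $\mathcal T_n$ gives the Hankel
matrix, so
\begin{equation}\label{eq:top}
\Delta_n=(-1)^{\binom n2}\,[t^n]\,\Theta_n.
\end{equation}

\begin{lemma}[Ratio of consecutive minors]\label{lem:ratio}
For $1\le k\le n$, let
\[
G^{(k)}:=I+t\begin{pmatrix}f&z^kf\\-z^{-k}f&-f\end{pmatrix}.
\]
The coefficient of $z^0$ in the upper-left entry of $(G^{(k)}_+)^{-1}$ is the
power series $\Theta_{k-1}/\Theta_k$.
\end{lemma}

\begin{proof}
Let $(v,w)^{\mathsf T}$ be the first column of $(G^{(k)}_+)^{-1}$, and put
$u=v+z^kw$. Both $v$ and $w$ contain only nonnegative powers of $z$. The first
column of $G^{(k)}(G^{(k)}_+)^{-1}=G^{(k)}_-$ is
\[
\bigl(v+tfu,\ \ w-tz^{-k}fu\bigr)^{\mathsf T},
\]
and its part with nonnegative powers of $z$ is $(1,0)^{\mathsf T}$. Write
$[\,\cdot\,]_{\ge i}$ for the part with $z$-exponent at least $i$. Then
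\[
v=1-t[fu]_{\ge0},\qquad z^kw=t[fu]_{\ge k}.
\]
Adding these identities shows that $u$ involves only $z^0,\ldots,z^{k-1}$, and
that its coefficient vector satisfies
\[
(I+t\,\mathcal T_k)(u_0,\ldots,u_{k-1})^{\mathsf T}=(1,0,\ldots,0)^{\mathsf T}.
\]
Deleting the first row and column of $\mathcal T_k$ leaves $\mathcal T_{k-1}$.
Cramer's rule therefore gives $u_0=\Theta_{k-1}/\Theta_k$. Finally,
$u_0=[z^0]v$, because $k\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Each $G^{(k)}$ has slope at most $2n$. Factor these $n$ series in parallel
modulo $t^{n+1}$. By Lemmas~\ref{lem:arith} and~\ref{lem:ratio}, further depth
$O(\log n)$ gives all the ratios $\Theta_{k-1}/\Theta_k$, and then
\[
\Theta_n=\Bigl(\prod_{k=1}^n\frac{\Theta_{k-1}}{\Theta_k}\Bigr)^{-1},
\]
modulo $t^{n+1}$. By \eqref{eq:top}, the depth of $\Delta_n$ is at most
$d(n+1,2n)+O(\log n)$. Corollary~\ref{cor:depth} proves the theorem for
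infinite fields.

The size of the field was used only to supply points for
Lemma~\ref{lem:interp}. With $m$ and $\nu$ as in the proof of
Corollary~\ref{cor:depth}, every such use needs at most $K_\nu^{O(m)}$ points.
The logarithm of this number is $O(2^\nu2^{\nu^2})=O(8^\nu\log n)$. For a
sufficiently large $C_0$, the same construction therefore works over every
field with at least $2^{D(n)}$ elements.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proposition}[Separation in terms of $n$]\label{prop:n}
Over every field and for every $n\ge4$, there is a multilinear polynomial
$Q_n$ of depth at most $\log n\cdot2^{O(\sqrt{\log\log n})}$ whose multilinear
formulas all have size $n^{\Omega(\log n)}$.
\end{proposition}

\begin{proof}
If $\F$ is infinite, take $Q_n=H_\alpha$ with $\alpha$ as in
Theorem~\ref{thm:lower}. This is $\Delta_n$ composed with linear forms of
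depth $O(\log n)$, so Theorem~\ref{thm:upper} gives the upper bound.

Suppose that $\F$ is finite, and let $\xi$ be an indeterminate. There are at
least $2^{5n+1}>\deg\Phi$ polynomials of degree at most $5n$ in $\F[\xi]$. By
Lemma~\ref{lem:locus}, we may choose nodes $\alpha_i(\xi)$ among them so that
$\Phi(\alpha(\xi))\ne0$. Write
\[
H_{\alpha(\xi)}(x)=\sum_{k=0}^{5n^3}\xi^kH^{(k)}(x),
\qquad
Q_n(x,w):=\sum_{k=0}^{5n^3}w_kH^{(k)}(x),
\]
where the $w_k$ are new variables. Then $Q_n$ is multilinear over $\F$. The
substitution $w_k=\xi^k$ turns a multilinear formula for $Q_n$ into a
multilinear formula over $\F(\xi)$ for a full-rank polynomial. The lower bound
follows from Theorem~\ref{thm:raz}.

For the upper bound, take an extension $\F'$ of $\F$ of degree $e=O(D(n))$,
large enough both for Theorem~\ref{thm:upper} and for interpolation in $\xi$.
Over $\F'$, that theorem and Lemma~\ref{lem:interp} compute $Q_n$ in depth
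$O(D(n))$. Fix a basis of $\F'$ over $\F$ whose first element is $1$, and
represent the value of each gate by its $e$ coordinates in $\F[x,w]$. A sum or
product is simulated in depth $O(\log e)$, and the first coordinate of the
output is $Q_n$. The total depth is $O(D(n)\log D(n))$. This has the required
form, because $\log D(n)=O(\log\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $C_1>0$ so that $Q_n$ has depth at most
$\log n\cdot2^{C_1\sqrt{\log\log n}}$ for all $n\ge4$. Given a large $s$, put
\[
\lambda=\frac{\log s}{2^{C_1\sqrt{\log\log s}}},\qquad
n=\lfloor2^\lambda\rfloor,\qquad P_s=Q_n.
\]
Then $4\le n\le s$, so $P_s$ has a formula of depth at most $\log s$. This
formula has size at most $s$. Every multilinear formula for $P_s$ has size
\[
2^{\Omega(\lambda^2)}
=s^{\,\Omega\left(\log s\,/\,2^{2C_1\sqrt{\log\log s}}\right)}.
\]
Taking $C=2C_1+1$ completes the proof.
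\end{proof}

\section{Further consequences and complexity-theoretic implications}

The separation can also be read as a statement about parallel time.

\begin{corollary}[Multilinear depth]
Over every field, $P_s$ has depth at most $\log s$. Every fan-in-two circuit
for $P_s$ whose gates all compute multilinear polynomials has depth at least
$(\log s)^{2-o(1)}$, whatever its size.
\end{corollary}

\begin{proof}
Such a circuit of depth $d$ unfolds into a multilinear formula of size at most
$2^d$. Apply Theorem~\ref{thm:main}.
\end{proof}

A polynomial is \emph{set-multilinear} with respect to a partition of its
variables if each monomial contains exactly one variable from each part. Raz
showed that formulas of size $s$ for such polynomials can be made
set-multilinear at polynomial cost when the degree is
$O(\log s/\log\log s)$ \cite{Raz13}. This cannot be extended to all degrees.

\begin{theorem}[Set-multilinear polynomials]
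Over every infinite field, the polynomials in Theorem~\ref{thm:main} may be
taken to be set-multilinear, with parts of size two and degree $s^{o(1)}$.
\end{theorem}

\begin{proof}
With $\alpha$ as in Theorem~\ref{thm:lower}, define
\[
H^*(x,x'):=\sum_{|S|=n}V_S^2\prod_{i\in S}x_i\prod_{i\notin S}x'_i
=\Bigl(\prod_ix'_i\Bigr)H_\alpha(x_1/x'_1,\ldots,x_{2n}/x'_{2n}).
\]
This is set-multilinear of degree $2n$, with parts $\{x_i,x'_i\}$. Setting
every $x'_i$ to $1$ recovers $H_\alpha$, so the lower bound persists.

For the upper bound, replace $x'_i$ by $1-t(1-x'_i)$. The result has degree at
most $n$ in $t$, and it equals $H^*$ at $t=1$. Modulo $t^{n+1}$, we may replace
the inverse of $1-t(1-x'_i)$ by $\sum_{k\le n}t^k(1-x'_i)^k$. This gives a
polynomial of degree $O(n^2)$ in $t$ which has depth $D(n)+O(\log n)$ at each
constant value of $t$. Use Lemma~\ref{lem:interp} to extract the coefficients
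of $t^0,\ldots,t^n$, and add them. Now choose $n$ as in the proof of
Theorem~\ref{thm:main}; this $n$ is $s^{o(1)}$.
\end{proof}

\paragraph{The reach of the full-rank criterion.}
Over every infinite field, $H_\alpha$ is a full-rank polynomial with general
formulas of size $n^{(\log n)^{o(1)}}$. The conclusion of
Theorem~\ref{thm:raz} is therefore false for general formulas, and no
refinement of its proof can remove the multilinearity assumption.

\paragraph{Relation to constant depth.}
When the nodes are distinct, the linear map
$x\mapsto(\sum_i\alpha_i^kx_i)_{0\le k\le2n-2}$ is surjective. Hence $\Delta_n$
is obtained from $H_\alpha$ by a linear substitution. In characteristic zero,
Ferman's lower bound \cite[Theorem~1.2]{Ferman} then shows that $H_\alpha$ has
no constant-depth circuits of size polynomial in $n$, even with unbounded
fan-in.

\section{Conclusion}

Non-multilinear gates reduce the formula size of some multilinear polynomials
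by a superpolynomial amount, over every field. Both sides of the separation
come from the Hankel determinant. Its nodes can collide along any perfect
matching, which makes it hard for multilinear formulas. Its description by
$2\times2$ matrix series allows a general formula to exploit cancellation.

Three questions remain. Our exponent is $(\log s)^{1-o(1)}$, and we do not know
whether $\Omega(\log s)$ can be reached; polynomial-size formulas for
$\Delta_n$ would suffice. Our explicit nodes have exponentially many bits,
while our short nodes, including those used over finite fields, come from an
existence argument. It would be useful to prove full rank for a simple choice
such as $\alpha_i=2^i$. Finally, the corresponding question for circuits is not
addressed here, since it would require superpolynomial lower bounds for
multilinear circuits.

\end{document}
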